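\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\K}{\mathcal K}
\newcommand{\F}{\mathcal F}
\newcommand{\Forb}{\mathrm{Forb}}
\newcommand{\sm}{\smallsetminus}
\newcommand{\sub}{\subseteq}
\newcommand{\es}{\emptyset}

\newenvironment{txteq}
 {\begin{equation}\begin{minipage}[c]{0.85\textwidth}\em}
 {\end{minipage}\end{equation}\ignorespacesafterend}

\begin{document}

\title{Countable homogeneous triangle-free $3$-hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A $3$-uniform hypergraph is \emph{triangle-free} if any four of its vertices span at most two edges.
We classify the countably infinite homogeneous triangle-free $3$-uniform hypergraphs.
There are $2^{\aleph_0}$ of them, and each is the limit of a free amalgamation class.
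\end{abstract}

\maketitle

\section{Introduction}

A relational structure is \emph{homogeneous} if each isomorphism between finite induced substructures is the restriction of an automorphism.
For one binary relation, the countable homogeneous structures are well understood.
Woodrow~\cite{W} found the triangle-free graphs among them, and Lachlan and Woodrow~\cite{LW} found all graphs.
Partial orders, tournaments and digraphs were treated by Schmerl~\cite{S}, Lachlan~\cite{L} and Cherlin~\cite{C}, respectively.
Further classifications are built on these lists, for example those of the connected-homogeneous graphs~\cite{GM} and digraphs~\cite{H}.
We refer to~\cite{M} for a survey.

For ternary relations, lists of this kind are missing, even in the first case, that of $3$-uniform hypergraphs.
The finite homogeneous ones were determined by Lachlan and Tripp~\cite{LT}.
Akhtar and Lachlan~\cite{AL} began the study of the infinite ones and dealt with those that are defined by a single forbidden subhypergraph.
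Koponen~\cite{K} investigated ternary homogeneous structures whose theory is simple, and Assari, Hosseinzadeh and Macpherson~\cite{AHM} investigated set-homogeneous hypergraphs.
For hypertournaments, Sullivan~\cite{Su} recently constructed uncountably many examples and Kone\v cn\'y~\cite{Ko} conjectured a classification.

In this paper we prove the ternary counterpart of Woodrow's theorem.
We classify the countably infinite homogeneous $3$-uniform hypergraphs in which the link of every vertex is a triangle-free graph, that is, which do not contain $K_4^-$ as a not necessarily induced subhypergraph.
Woodrow's list has four members.
Ours has $2^{\aleph_0}$, and it resembles the family of Henson's digraphs~\cite{He} in Cherlin's theorem: every member is obtained by forbidding finite hypergraphs in which each two vertices lie in an edge.
As far as we know, this is the first classification of an uncountable family of homogeneous hypergraphs that assumes nothing about their theory or about the number or size of their minimal forbidden subhypergraphs.

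We do not obtain a classification of all homogeneous $3$-uniform hypergraphs.
We expect that the infinite ones are, up to complementation, the limits of free amalgamation classes and the generic two-graph, but this remains open even if the complete hypergraph on four vertices is omitted.

\medskip

Two of our tools come from the binary case.
Forcing a non-edge by a common neighbour goes back to~\cite{W}.
Deriving a new amalgamation class from a given one, in order to apply the induction hypothesis to it, is the method of~\cite{LW,L,C}.
The new difficulty is that amalgamating two vertices over a base leaves one triple undecided for \emph{every} vertex of the base, and the vertices added to control these triples create further undecided triples.

\medskip

Section~\ref{sec_basics} fixes the notation.
Section~\ref{sec_main} contains the classification (Theorem~\ref{thm_main}) and some consequences, and Section~\ref{sec_overview} outlines the proof.
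After providing the tools in Section~\ref{sec_tools}, we carry out the proof in Sections~\ref{sec_transversal}--\ref{sec_irred}.

\section{Basics}\label{sec_basics}

All hypergraphs are $3$-uniform and countable, and all subhypergraphs are induced.
We do not distinguish between a set of vertices and the subhypergraph it induces, and we write $xyz$ for $\{x,y,z\}$.
The \emph{link} of a vertex~$v$ is the graph whose edges are the pairs $xy$ such that $vxy$ is an edge.
By $N(a,b)$ we denote the set of vertices that form an edge with $a$ and~$b$.
The \emph{cone} over a graph~$G$ consists of $G$ and one new vertex with link~$G$; all its edges contain the new vertex.

A hypergraph is \emph{triangle-free} if all its links are.
Equivalently, any four vertices span at most two edges.
A pair of vertices is \emph{covered} if it lies in an edge, and a hypergraph is \emph{irreducible} if all its pairs are covered.
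Note that an irreducible triangle-free hypergraph with more than one vertex is either a single edge or has at least five vertices.

Adding an \emph{$a$-leaf at~$f$} to a hypergraph means adding a new vertex~$w$ together with the one edge $afw$.
A \emph{pendant extension} of~$D$ arises from~$D$ by successively adding leaves and isolated vertices.
The pendant extensions of the empty hypergraph are called \emph{degenerate}.
A subhypergraph of a pendant extension of~$D$ is a pendant extension of its intersection with~$D$.
If it is irreducible, then it lies in~$D$ or has at most three vertices.

An \emph{amalgamation class} is a non-empty class of finite hypergraphs that is closed under isomorphisms and subhypergraphs and has the amalgamation property, also over the empty set.
By Fra\"iss\'e's theorem, see~\cite{M}, these classes are exactly the \emph{ages}, that is, the classes of finite subhypergraphs, of the homogeneous hypergraphs.
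Each of them is the age of a unique homogeneous hypergraph, its \emph{limit}.
For an infinite hypergraph~$X$, we write $X\in\K$ if all finite subhypergraphs of~$X$ lie in~$\K$.

We call an amalgamation class \emph{proper} if its members are triangle-free, if it has arbitrarily large members, and if some member has an edge.
By Ramsey's theorem, large triangle-free hypergraphs contain large edgeless sets.

\section{The main result}\label{sec_main}

Let $\F$ be a set of finite irreducible triangle-free hypergraphs with at least three vertices each, and let $\Forb(\F)$ be the class of finite triangle-free hypergraphs into which no member of~$\F$ embeds.
The \emph{free amalgam} of two hypergraphs is their union without additional edges.
Each of its irreducible subhypergraphs lies in one of the two factors, and four vertices with at least three edges are irreducible.
So $\Forb(\F)$ is closed under free amalgams.
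We denote its limit by~$H_\F$.

\begin{thm}\label{thm_main}
A countably infinite triangle-free hypergraph is homogeneous if and only if it is isomorphic to $H_\F$ for some set $\F$ of finite irreducible triangle-free hypergraphs with at least three vertices each.
\end{thm}

The edgeless hypergraph is obtained if $\F$ contains the single edge.
Taking complements, the theorem also covers the hypergraphs in which any four vertices span at least two edges.

We may require that no member of~$\F$ embeds into another one, and then $H_\F$ determines~$\F$ up to isomorphism.
Steiner triple systems are irreducible and triangle-free, and by Doyen~\cite{D} there are arbitrarily large ones without proper subsystems of order greater than~$3$.
None of these embeds into a larger one.
So the list has $2^{\aleph_0}$ members.

Lachlan~\cite{L2} asked for an algorithm that decides whether some homogeneous structure embeds all members of one finite set and no member of another.
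In our setting, the theorem gives the following answer.

\begin{cor}
Let $\mathcal A$ and $\mathcal B$ be sets of finite triangle-free hypergraphs.
Some infinite homogeneous triangle-free hypergraph embeds all members of~$\mathcal A$ and no member of~$\mathcal B$ if and only if every member of~$\mathcal B$ has an irreducible subhypergraph with at least three vertices that embeds into no member of~$\mathcal A$.\qed
\end{cor}

We also obtain a converse of the Ne\v set\v ril--R\"odl theorem.

\begin{cor}
Let $\K$ be a class of finite triangle-free hypergraphs that is closed under isomorphisms and subhypergraphs and has arbitrarily large members.
The class of all linearly ordered members of~$\K$ has both the joint embedding property and the Ramsey property if and only if $\K=\Forb(\F)$ for some $\F$ as above.
\end{cor}

\begin{proof}
The ordered members of $\Forb(\F)$ have both properties by~\cite{NR}.
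Conversely, the two properties imply amalgamation for the ordered class~\cite{N}, and hence for~$\K$.
So Theorem~\ref{thm_main} applies.
\end{proof}

\section{Overview of the proof of Theorem~\ref{thm_main}}\label{sec_overview}

Let $\K$ be a proper class.
We call a finite hypergraph \emph{good} if all its pendant extensions lie in~$\K$.
Subhypergraphs and finite pendant extensions of good hypergraphs are good.
Our aim is to show that a finite hypergraph is good as soon as its irreducible subhypergraphs lie in~$\K$.

In Section~\ref{sec_transversal} we treat hypergraphs in which some vertex set meets every edge exactly once.
In Section~\ref{sec_degenerate} we show that the empty hypergraph is good, using an induction that runs over all proper classes at once.
Section~\ref{sec_reducible} reduces the goodness of a hypergraph to that of its irreducible subhypergraphs.
Section~\ref{sec_irred} shows that the irreducible members of~$\K$ are good.

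Throughout, we control triples by means of leaves.
A vertex can be added once all old vertices carry suitable leaves, but the new vertex then lacks some of these leaves itself.
We add those next, and so on, alternating between two kinds of leaves.
This process does not terminate.
However, the vertices added in one step are all alike, so Ramsey's theorem controls the triples among them, and no leaf is missing in the limit.

\section{Guards and trees}\label{sec_tools}

From now on, $\K$ is a proper class.
If $xfw$ and $zfw$ are distinct edges of a triangle-free hypergraph, then $xzf$ is not an edge.
We say that $w$ \emph{guards} the triple~$xzf$.

\begin{lem}\label{lem_amalg}
Let $X_1,X_2\in\K$ induce the same hypergraph on $X_0=X_1\cap X_2$.
If no vertex of $X_1-X_0$ has the same link on~$X_0$ as a vertex of $X_2-X_0$, then some hypergraph in~$\K$ with vertex set $X_1\cup X_2$ contains $X_1$ and~$X_2$ as subhypergraphs.
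\end{lem}

\begin{proof}
For finite hypergraphs this is the amalgamation property, as vertices with different links on~$X_0$ cannot be identified.
Since finitely many vertices of~$X_0$ suffice to distinguish finitely many links, the general case follows by compactness.
\end{proof}

Whenever we \emph{amalgamate}, we mean an application of this lemma.

\begin{lem}\label{lem_guard}
Let the vertex set of~$X$ be the disjoint union of $\{t\}$, $Y$ and $B\neq\es$, and assume that no edge contains both $t$ and a vertex of~$Y$.
Assume further that
\begin{enumerate}[\rm (i)]
\item $X-Y$ lies in~$\K$ and remains in~$\K$ when $t$-leaves at vertices of~$B$ are added;
\item $X-t$ lies in~$\K$ and remains in~$\K$ when isolated vertices and $v$-leaves at vertices of~$B$, with $v\in Y$, are added.
\end{enumerate}
Then $X$ together with some further edges $tvv'$, where $v,v'\in Y$, lies in~$\K$.
In particular, $X\in\K$ if $|Y|=1$.
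\end{lem}

\begin{proof}
For all $v\in Y$ and $f\in B$, add a vertex $w_{v,f}$ to $X-Y$ as a $t$-leaf at~$f$ and to $X-t$ as a $v$-leaf at~$f$.
To make the links distinct, add one more vertex, to $X-Y$ as a $t$-leaf and to $X-t$ as an isolated vertex.
In an amalgam, $w_{v,f}$ guards $tvf$.
\end{proof}

Let $E$ be a finite hypergraph with a set $\Lambda$ of vertices, called \emph{labels}, and a set of \emph{active} vertices.
We obtain $[E]$ from~$E$ as follows.
First, we add infinitely many isolated vertices.
Then we add infinitely many $a$-leaves at~$f$, for every active vertex~$f$ and every label $a\neq f$.
All new vertices are active, and we repeat the second step for them indefinitely.
Thus a tree is grown at every active vertex.

Let $E+y$ be an extension of~$E$ by an active vertex~$y$, and let $t,c$ be distinct labels such that no edge contains $y$ and~$t$.
Put $s_d=t$ for even~$d$ and $s_d=c$ for odd~$d$.
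In $[E+y]$, let $Z_0=\{y\}$ and let $Z_{d+1}$ be the set of $s_d$-leaves that were added at vertices of~$Z_d$.
The \emph{stage} $E_d$ arises from $[E+y]$ by deleting $Z_{d+1}$ and everything grown from it.
We also put $E_{-1}=[E]$ and $Z_{-1}=\es$.
Then $[E+y]$ is the union of the increasing sequence $E_0,E_1,\ldots$

\begin{lem}\label{lem_stages}
The following hold for every $d\geq0$.
\begin{enumerate}[\rm (i)]
\item No edge of~$E_d$ contains two vertices of $Z_d+s_d$, and $E_d-Z_d\cong E_{d-1}$.
\item If $E_{d-1}\in\K$, then it remains in~$\K$ when isolated active vertices and $a$-leaves at active vertices, with $a\in\Lambda$, are added repeatedly, provided that no $s_{d-1}$-leaf is added at a vertex of~$Z_{d-1}$.
\item If $E_d$ together with some further edges $s_dvv'$, where $v,v'\in Z_d$, lies in~$\K$, then $E_d\in\K$.
\end{enumerate}
\end{lem}

\begin{proof}
The first part of (i) holds by construction.
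After deleting~$Z_d$, the leaves at its vertices look like the isolated vertices added in the first step, with their trees.
As $E_{d-1}$ has infinitely many of these already, the second part follows.
In (ii), every finite part of the extension embeds into $E_{d-1}$, which has infinitely many vertices of each of the kinds added.

For (iii), we regard $Z_0\cup\dots\cup Z_d$ as an infinitely branching rooted tree of height~$d$.
All its automorphisms extend to~$E_d$.
The pairs $vv'$ in question form a triangle-free graph~$\Gamma$ on~$Z_d$.
So it suffices to find, for each $n\geq 3$, a complete $n$-ary subtree of height~$d$ whose top level is independent in~$\Gamma$.
Identify $Z_d$ with~$\mathbb N^d$.
By Ramsey's theorem, there is an infinite $A\sub\mathbb N$ such that adjacency of two increasing sequences from~$A$ depends only on the relative order of their entries.
Number the non-root nodes of the complete $n$-ary tree of height~$d$ in depth-first order with increasing elements of~$A$, and map each node to the sequence of numbers on the path to it.
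In the image, adjacency of two top nodes depends only on the level at which they split.
For every level there are three top nodes that pairwise split there.
Since $\Gamma$ has no triangle, no two top nodes are adjacent.
\end{proof}

\section{The case: hypergraphs with an exact transversal}\label{sec_transversal}

We begin with the cones.

\begin{lem}\label{lem_complete}
The cone over every complete bipartite graph lies in~$\K$.
\end{lem}

\begin{proof}
Let $M$ be the limit of~$\K$.
As its automorphism group is $2$-transitive, all sets $N(a,b)$ have the same size $\lambda\geq1$.

Suppose that $\lambda$ is finite.
The link of a vertex is then an infinite locally finite graph in which all non-adjacent pairs lie in one orbit.
So no two of its vertices have distance~$2$, its components are complete, and $\lambda=1$.
Take a non-edge $abc$ and let $abp$ and $pcd$ be edges.
Since $\lambda=1$, the vertices $a,b,c,d$ are distinct and span no edge.
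Every automorphism that fixes $a,b,c$ fixes~$d$.
But by homogeneity $abc$ lies in arbitrarily large edgeless sets, and $d$ can be mapped to any further vertex of such a set while $a,b,c$ are fixed.
Thus $\lambda$ is infinite.

For a finite edgeless set $I+u$ with $u\notin I\neq\es$, let $C(u,I)=\bigcap_{i\in I}N(u,i)$.
Its size depends only on~$|I|$ and does not increase with~$|I|$.
If $J\sub N(a,b)$ is edgeless, then so are $J+a$ and $J+b$, and $b\in C(a,J)$.
Hence $C(u,I)$ is never empty.
Suppose that it is finite for some~$I$.
Then there is an~$n$ such that $C(u,I)=C(u,I+j)$ whenever $|I|=n$ and $I+u+j$ is edgeless.
Choose an edgeless $I+u\sub N(a,b)$ with $|I|=n$, and let $x\in C(u,I)$.
Taking $j=a$ and $j=b$, we obtain the edges $uxa$ and $uxb$.
This is impossible, as $uab$ is an edge.

So $C(u,I)$ is infinite and contains arbitrarily large edgeless sets~$J$.
The triples that meet both $I$ and~$J$ are guarded by~$u$.
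Therefore $I+J+u$ is the cone over the complete bipartite graph with sides $I$ and~$J$.
\end{proof}

\begin{lem}\label{lem_bipartite}
The cone over every finite bipartite graph lies in~$\K$.
\end{lem}

\begin{proof}
First, we show that
\begin{txteq}\label{eq_isolated}
for all~$n$, the cone over $K_{n,n}$ with $n$ additional isolated vertices lies in~$\K$.
\end{txteq}
Let $m$ be large and let $I=\{0,1\}^m\times\{1,\ldots,n\}$ be edgeless.
For $j\leq m$, let the link of~$t_j$ be the complete bipartite graph on~$I$ given by the $j$-th coordinate.
Amalgamate these cones over~$I$.
Each triple $t_jt_ki$ with $i\in I$ is guarded by a vertex whose $0$-$1$-vector is complementary to that of~$i$.
Among the~$t_j$ we find an edgeless set $T_1\cup T_2$ with disjoint parts of size~$n$.
Let $i$ have the zero vector, and let $J$ consist of the $n$ vertices whose vector is the characteristic vector of~$T_1$.
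Then $J\cup T_1\cup T_2$ is edgeless, and the link of~$i$ on it shows~(\ref{eq_isolated}).

Next, we show that
\begin{txteq}\label{eq_chain}
the cone over a graph on $A+p+q$ lies in~$\K$ if its edges join $p$ to all of~$A$ and $q$ to some subset of~$A$.
\end{txteq}
It suffices to treat the case that $|A|=2n$ and the subset has size~$n$.
Let $A'\sub A$ and $B'\sub B$, where $A,B$ are disjoint of size $2n$ and $A',B'$ have size~$n$.
By~(\ref{eq_isolated}), we can amalgamate over the edgeless set $A\cup B$ a vertex~$t$ whose link is complete bipartite between $A$ and~$B$ and a vertex~$t'$ whose link is complete bipartite between $A'$ and~$B'$.
As the link of~$t$ is triangle-free, $N(t,t')$ misses $A$ or~$B$, say~$A$.
So $A+t+t'$ is edgeless.
For $b\in B'$, the triple $tt'b$ is guarded by any vertex of~$A'$.
Hence the link of~$b$ on $A+t+t'$ shows~(\ref{eq_chain}).

Now let $G$ be bipartite with sides $I$ and~$T$, and let $m$ be large.
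For every $|T|$-subset $S$ of $\{t_1,\ldots,t_m\}$ take a copy of~$G$ with sides $S$ and~$I_S$, where the sets $I_S$ are disjoint.
In the union of these copies, give every~$t_j$ one new private neighbour and give all~$t_j$ one new common neighbour.
Let $A$ be the set of vertices other than the~$t_j$, and let $A_j$ be the neighbourhood of~$t_j$.
By~(\ref{eq_chain}), we can amalgamate the~$t_j$ over the edgeless set $A+p+q$, where the link of~$t_j$ joins $p$ to~$A$ and $q$ to~$A_j$.
The triples $t_jt_ka$ with $a\in A$ are guarded by~$p$, and the triples $t_jt_kq$ by the common neighbour.
Some~$S$ is edgeless, and then $S+I_S+q$ is the cone over~$G$.
\end{proof}

\begin{lem}\label{lem_cones}
The cone over every finite triangle-free graph lies in~$\K$.
\end{lem}

\begin{proof}
By induction on~$|G|$, we prove this for all graphs~$G'$ that arise from a triangle-free graph~$G$ by successively adding vertices of degree at most~$1$.
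If $G$ is complete, then $G'$ is a forest and Lemma~\ref{lem_bipartite} applies.
So let $x,z\in G$ be non-adjacent.
Let $V$ consist of the vertices of $G'-x-z$ and two new vertices $u,u'$.
Let $G_x$ be the graph on $V+x$ given by $G'-z$ and the edges $xu,xu'$.
Let $G_z$ be the graph on $V+z$ given by $G'-x$ and the edge~$zu$.

Add to the edgeless set $V+x$ a vertex~$t$ with link~$G_x$ and a vertex~$s$ whose link joins $x$ to all of~$V$.
The result lies in~$\K$ by Lemma~\ref{lem_guard} with $Y=\{s\}$: condition (i) holds by induction and (ii) by Lemma~\ref{lem_bipartite}.
Do the same for~$z$, and amalgamate over $V+t+s$, where $u'$ distinguishes the links of $x$ and~$z$.
The triples $xzf$ with $f\in V$ are guarded by~$s$, and $xzt$ is guarded by~$u$.
So the amalgam contains the cone over~$G'$.
\end{proof}

The next lemma lets us pass from one apex to many.

\begin{lem}\label{lem_tops}
Let the vertex set of a finite hypergraph~$F$ be the disjoint union of $Q$, $I$ and~$T$.
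Assume that every edge either lies in~$Q$, or meets $I$ and has exactly one vertex in~$T$.
Consider the graphs~$G$ that arise from a union of copies of links of vertices of~$T$, taken on $Q\cup I$ and glued along~$Q$, by successively adding vertices of degree at most~$1$.
If for each such~$G$ the cone over~$G$ together with the edges of~$Q$ lies in~$\K$, then $F\in\K$.
\end{lem}

\begin{proof}
Let $m$ be large.
For every $|T|$-subset $S$ of $\{t_1,\ldots,t_m\}$ take a copy of~$F$ on $Q\cup I_S\cup S$, where the sets $I_S$ are disjoint.
Let $B=Q\cup\bigcup_S I_S$, and let $G_j$ be the link of~$t_j$ in the union of these copies.
For every $f\in B$, add a new vertex~$w_f$ and the edge $fw_f$ to all~$G_j$.
Add to each~$G_j$ a private edge on two further new vertices, which are isolated in the other graphs.
By assumption, we can amalgamate the~$t_j$ with these links over $B$ and the new vertices.
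Every triple $t_jt_kf$ with $f\in B$ is guarded by~$w_f$.
Some $S$ is edgeless, and then $Q\cup I_S\cup S$ is a copy of~$F$.
\end{proof}

Lemma~\ref{lem_cones} and Lemma~\ref{lem_tops} with $Q=\es$ give the main result of this section.

\begin{prop}\label{prop_transversal}
If a vertex set~$T$ meets every edge of a hypergraph~$F$ exactly once and the vertices of~$T$ have triangle-free links, then $F\in\K$.\qed
\end{prop}

\section{The case: degenerate hypergraphs}\label{sec_degenerate}

A \emph{frame}~$H$ over a finite hypergraph~$A$ is a family $(G_a)_{a\in A}$ of graphs on a common finite set~$I$ disjoint from~$A$.
Let $A*H$ be the hypergraph on $A\cup I$ whose edges are those of~$A$ and the triples $aij$ with $ij\in G_a$.
The frame is \emph{admissible} if all $G_a$ are triangle-free and if, for every edge $Q$ of~$A$, the set~$I$ has a linear order in which no vertex has earlier neighbours in all three graphs $G_a$ with $a\in Q$.

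Our first aim is to show that $Q*H\in\K$ if $Q$ is a single edge and $H$ is admissible.

\begin{lem}\label{lem_forest}
Let $H$ be a frame over a single edge~$Q$ whose three graphs are edge-disjoint and have a forest as their union.
Then $Q*H\in\K$.
\end{lem}

\begin{proof}
We apply Lemma~\ref{lem_tops}, where $I$ and~$T$ are the two colour classes of the forest.
Every graph~$G$ to be considered there is a forest in which the three vertices of~$Q$ lie in distinct components.
So $G$ has a $2$-colouring in which one class contains exactly one vertex of~$Q$.
The cone over~$G$ together with the edge~$Q$ is triangle-free, and this class meets each of its edges exactly once.
Thus it lies in~$\K$ by Proposition~\ref{prop_transversal}.
\end{proof}

\begin{lem}\label{lem_edge}
If $H$ is an admissible frame over a single edge~$Q$, then $Q*H\in\K$.
\end{lem}

\begin{proof}
Let $\Lambda=Q$ and let the vertices outside~$Q$ be active.
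We show $[Q*H]\in\K$ by induction on~$|I|$.
For $I=\es$ this is Lemma~\ref{lem_forest}.
Otherwise, let $y$ be the last vertex of~$I$.
It is isolated in~$G_t$ for some $t\in Q$.
Let $c\in Q-t$ and $E=Q*H-y$.
We show by induction on~$d$ that the stage $E_d$ lies in~$\K$, simultaneously for all frames on~$I$ that are admissible by the given order and in which $y$ is isolated in~$G_t$.
For $d=-1$ this is the outer induction hypothesis.

Let $d\geq0$, and put $s=s_d$, $Y=Z_d$ and $Z=Z_{d-1}$.
Write $Q=\{s,a,b\}$, where $b=s_{d-1}$ if $d\geq1$.
Let $P$ be $E_d-Y$ together with an $s$-leaf $w_{v,f}$ at~$f$, for all $v\in Y$ and all $f\in E_d-Y-Q$.
These leaves will guard the triples $svf$.
To obtain guards for $sva$ and~$svb$, we show the following:
\begin{txteq}\label{eq_q}
some $P^*\in\K$ arises from~$P$ by adding vertices $q_a,q_b$, the edges $saq_a$ and $sbq_b$, and possibly edges $bq_az$ with $z\in Z+q_b$.
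\end{txteq}

Let $R$ be $P$ with a new $b$-leaf at every vertex outside $Q\cup Z$.
Let $R'$ be $R$ with a new $a$-leaf at every vertex outside~$Q$.
Then $R'\in\K$ by Lemma~\ref{lem_stages}.
Let $R_a$ arise from~$R'$ by deleting all edges at~$a$ except for $Q$ and the edges of the new $a$-leaves.
Let $R_b$ arise from~$R$ by deleting all edges at~$b$ except for $Q$ and the edges of the new $b$-leaves, and by adding an isolated vertex.

Both $R_a$ and $R_b$ lie in~$\K$.
Indeed, replacing $G_a$ or~$G_b$ by an edgeless graph yields another frame to which the induction hypothesis applies.
The deletion cuts some subtrees off, and these embed into the trees grown at the isolated vertices.
So the finite parts of $R_a$ and~$R_b$ embed into stage $d-1$ of the respective new frame.

Rename the vertex~$a$ of~$R_a$ to~$q_b$, and amalgamate with~$R'$ over $R'-a$.
The triples $aq_bf$ with $f\in R-Q$ are guarded by the new $a$-leaves, and $aq_bs$ and $aq_bb$ are guarded by $b$ and~$s$, respectively.
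So $R+q_b\in\K$, where $sbq_b$ is the only edge at~$q_b$.
Now rename the vertex~$b$ of~$R_b$ to~$q_a$ and its additional isolated vertex to~$q_b$, and amalgamate with $R+q_b$ over $R+q_b-b$.
In the same way, all triples $bq_af$ with $f\in P-Z$ are guarded.
This shows~(\ref{eq_q}).

Let $X$ consist of $P^*-s$ and~$Y$, where the edges meeting~$Y$ are those of~$E_d$ and all triples $vfw_{v,f}$, $vaq_a$ and $vbq_b$ with $v\in Y$.
The set consisting of $a$, $b$ and all $w_{v,f}$ meets every edge of~$X$ exactly once.
The link of $w_{v,f}$ is a single edge.
The links of $a$ and~$b$ are triangle-free on~$E_d$, and in both links the neighbourhoods of $q_a$ and~$q_b$ are independent, since they lie in $Y$, in $Y+q_a$ or in $Z+q_b$.
Hence $X\in\K$ by Proposition~\ref{prop_transversal}.

We amalgamate $X$ and~$P^*$ over $P^*-s$; note that $ab$ lies in the link of~$s$ but in no link of a vertex of~$Y$.
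All triples $svf$ with $v\in Y$ and $f\in E_d-Y-s$ are guarded.
So $E_d\in\K$ by Lemma~\ref{lem_stages}\,(iii).
\end{proof}

Let $\K^*$ be the class of all $A\in\K$ such that $A*H\in\K$ for every admissible frame~$H$ over~$A$.

\begin{lem}\label{lem_star}
The class $\K^*$ is proper.
\end{lem}

\begin{proof}
An admissible frame over a subhypergraph of~$A$ extends to one over~$A$ by edgeless graphs.
So $\K^*$ is closed under subhypergraphs.
It contains all edgeless hypergraphs by Proposition~\ref{prop_transversal} and the single edge by Lemma~\ref{lem_edge}.

It remains to amalgamate two members $A+x$ and $A+z$ of~$\K^*$ without identifying $x$ and~$z$.
Suppose that this is impossible.
Then each of the finitely many $D\in\K$ on $A+x+z$ that extend both has an admissible frame~$H_D$ with $D*H_D\notin\K$.
Let $H$ be the disjoint union of these frames.
For every vertex $i$ of~$H$, add a new vertex~$w_i$ and the edge $iw_i$ to both $G_x$ and~$G_z$.
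Also add an edge on two new vertices to~$G_x$ alone.
The restrictions of this frame to $A+x$ and to $A+z$ are admissible, so they yield two members of~$\K$, which we amalgamate.
The amalgam induces some~$D$ on $A+x+z$.
Since every triple $xzi$ is guarded by~$w_i$, it contains $D*H_D$, a contradiction.
\end{proof}

\begin{prop}\label{prop_degenerate}
Every degenerate hypergraph lies in every proper class.
\end{prop}

\begin{proof}
Let $F\neq\es$ be finite and degenerate; we use induction on~$|F|$.
Order the vertices so that each is the last vertex of at most one edge.
Note that $F$ is triangle-free.
We define $I\sub F$ along this order.
A vertex that is last in no edge belongs to~$I$.
A vertex that is last in an edge belongs to~$I$ if and only if exactly one of the other two vertices of that edge does.
Then $I\neq\es$ and every edge has either no or two vertices in~$I$.
So $F=A*H$ for $A=F-I$ and a frame~$H$ on~$I$.

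Let $Q$ be an edge of~$A$ with last vertex~$c$, and let $i\in I$ have an earlier neighbour~$j$ in~$G_c$.
As $c$ is last in~$Q$, it is not last in $cij$.
So $i$ comes after all vertices of~$Q$.
Then every earlier neighbour of~$i$ in a graph $G_a$ with $a\in Q$ gives an edge in which $i$ is last, and there is only one such edge.
Thus $H$ is admissible.
By Lemma~\ref{lem_star} and induction we have $A\in\K^*$, and hence $F\in\K$.
\end{proof}

\section{The case: reducible hypergraphs}\label{sec_reducible}

From now on, there are two labels and all vertices, including the labels, are active.

\begin{lem}\label{lem_twolabels}
Let $c,t$ be distinct vertices of a finite hypergraph~$D$ such that $D-c$ and $D-t$ are good.
If $[D]\in\K$ for $\Lambda=\{c,t\}$, then $D$ is good.
\end{lem}

\begin{proof}
We show by induction that $[E]\in\K$ for every finite pendant extension~$E$ of~$D$.
Let $[E]\in\K$ and let $y$ be a new leaf or isolated vertex.
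If $cty$ is an edge, then $[E+y]\cong[E]$.
So by symmetry we may assume that no edge contains $y$ and~$t$, and the stages $E_d$ are defined.

Let $d\geq0$ and $E_{d-1}\in\K$.
We apply Lemma~\ref{lem_guard} to~$E_d$, the vertex~$s_d$ and the set~$Z_d$.
Its condition~(i) holds by Lemma~\ref{lem_stages}\,(i) and~(ii).
Its condition~(ii) holds because $E_d-s_d$ is a pendant extension of the good hypergraph $D-s_d$.
Now Lemma~\ref{lem_stages}\,(iii) gives $E_d\in\K$.
So all stages lie in~$\K$, and so does their union $[E+y]$.
\end{proof}

\begin{prop}\label{prop_reducible}
A finite hypergraph is good if all its irreducible subhypergraphs are good.
\end{prop}

\begin{proof}
Let $D$ be such a hypergraph.
If $|D|\leq3$, then $D$ is degenerate and hence good by Proposition~\ref{prop_degenerate}.
So let $|D|\geq4$.
By induction, its proper subhypergraphs are good, and we may assume that some pair $xz$ is not covered.
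Take two other vertices $c,t$ as labels.
Every edge of~$[D]$ outside~$D$ contains a label and a new vertex, so $xz$ is not covered in~$[D]$.
Since $[D]-z$ and $[D]-x$ are pendant extensions of the good hypergraphs $D-z$ and $D-x$, Lemma~\ref{lem_guard} gives $[D]\in\K$.
Thus $D$ is good by Lemma~\ref{lem_twolabels}.
\end{proof}

\section{The case: irreducible hypergraphs}\label{sec_irred}

A pair of vertices is \emph{full} if it forms an edge with every other vertex.
In a triangle-free hypergraph, every edge that meets a full pair contains it.
So there is at most one full pair if there are at least four vertices.
For a hypergraph~$U$, let $\Sigma U$ consist of~$U$ and two new vertices that form a full pair and lie in no other edges.
If $U$ is a single edge, we write $\Sigma_5$ for~$\Sigma U$.

Throughout this section, $D\in\K$ is irreducible with at least five vertices, and all smaller irreducible members of~$\K$ are good.
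By Proposition~\ref{prop_reducible}, all proper subhypergraphs of~$D$ are good.

\subsection{Adding one vertex}

Let $E\in\K$ be a finite pendant extension of~$D$, and let $y$ be a new vertex that is isolated or lies in the one edge~$xfy$.
If $y$ is isolated, then all conditions on $x$ and~$f$ are to be ignored.
Let $c,t\in D\sm\{x,f\}$ be distinct.

Let $E'$ be either $E$ itself or a member of~$\K$ that arises from~$E$ by adding a vertex~$s$ with the edge $cts$ and at most one further edge $c't's$.
Here we require $c',t'\in D\sm\{c,t\}$ and $\{c',t'\}\neq\{x,f\}$.
Note that $E'-c$ and $E'-t$ are pendant extensions of $D-c$ and $D-t$, so they are good.

A \emph{preparation} of~$E'$ is a member $E''$ of~$\K$ that arises from~$E'$ by adding a vertex~$w_g$ for every $g\in E\sm\{c,t\}$, such that $cgw_g$ is an edge and all other edges at~$w_g$ contain~$t$.
It is \emph{clean} if all irreducible subhypergraphs of $E''-c$ are good.

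\begin{lem}\label{lem_prep}
A preparation $E''$ exists.
In every preparation, each irreducible subhypergraph of $E''-c$ is good or has the form $\Sigma U$, with full pair $tw_g$ for some~$g$ and with an irreducible $U\sub E'-c-t$ that has at least three vertices.
\end{lem}

\begin{proof}
Add the $c$-leaves $w_g$ to the good hypergraph $E'-t$, and amalgamate with~$E'$ over $E'-t$.
This is possible because $t$ lies in more than one edge of~$D$.
The amalgam is a preparation.

Let $Z\sub E''-c$ be irreducible.
If $|Z|\leq3$ or $Z\sub E'-c$, then $Z$ is good.
So let $|Z|\geq4$ and $w_g\in Z$.
Since all edges of~$Z$ at~$w_g$ contain~$t$, the pair $tw_g$ is full in~$Z$.
Hence $Z=\Sigma U$ for $U=Z-t-w_g$, and the pairs in~$U$ are covered by edges inside~$U$.
As these edges avoid~$t$, no vertex~$w_h$ lies in~$U$.
\end{proof}

\begin{lem}\label{lem_add}
Assume that $E'$ has a clean preparation.
If $E'=E$, then $E+y$ lies in~$\K$, possibly after adding the edge $cty$.
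If $E'\neq E$, then $E+y\in\K$.
\end{lem}

\begin{proof}
Let $E''$ be a clean preparation.
Let $X$ arise from $E''-c$ by adding~$y$ with its edge~$xfy$, with all edges $gw_gy$ and, if $s$ exists, with the edge~$tsy$.
We show that
\begin{txteq}\label{eq_small}
every irreducible $Z\sub X$ with $y\in Z$ has at most three vertices.
\end{txteq}

First, let $t\notin Z$.
Then $s\notin Z$, since only $tsy$ covers~$sy$.
If some $w_g$ lies in~$Z$, then $gw_gy$ is the only edge of~$Z$ at~$w_g$.
Otherwise, $xfy$ is the only possible edge of~$Z$ at~$y$.
In both cases $|Z|\leq3$.

Now let $t\in Z$ and suppose $|Z|\geq4$.
As $ty$ is covered, $s$ exists and lies in~$Z$.
If $w_g\in Z$, then $g\in Z$, since $w_gy$ is covered.
So $Z$ contains a vertex of $E-t$.
Every such vertex shares an edge with~$s$, and this edge can only be $c't's$.
Hence $Z\cap E=\{t,c',t'\}$.
Because of $\{c',t'\}\neq\{x,f\}$, the edge $xfy$ does not lie in~$Z$.
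So in order to cover $c'y$ and~$t'y$, both $w_{c'}$ and~$w_{t'}$ must lie in~$Z$.
The three pairs among $s,w_{c'},w_{t'}$ can be covered only by edges containing~$t$.
Thus they form a triangle in the link of~$t$ in~$E''$.
This contradiction shows~(\ref{eq_small}).

By~(\ref{eq_small}), the cleanness of~$E''$ and Proposition~\ref{prop_reducible}, we have $X\in\K$.
The link of~$c$ has an edge joining $t$ to a vertex of~$D$, and the link of~$y$ has none.
So we can amalgamate $X$ and~$E''$ over $E''-c$.
Each triple $cyg$ with $g\in E\sm\{c,t\}$ is guarded by~$w_g$, and $cyt$ is guarded by~$s$ if $s$ exists.
\end{proof}

We shall always apply this lemma twice.
The first application adds a $c$-leaf~$s$ at~$t$, with $c',t'$ in the roles of~$c,t$, and so produces an $E'\neq E$.
The second application adds~$y$.

\subsection{The hypergraph $\Sigma_5$}

\begin{lem}\label{lem_sigma}
If $\Sigma_5\in\K$, then $\Sigma_5$ is good.
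\end{lem}

\begin{proof}
The assumptions of this section hold for $D=\Sigma_5$.
Let $e_1e_2$ be its full pair and let $U_0$ be the edge formed by the other three vertices.
By Lemma~\ref{lem_twolabels}, it suffices to show $[D]\in\K$ for $\Lambda=\{e_1,e_2\}$.

In the limit of~$\K$, the links of $e_1$ and~$e_2$ are edgeless on $N(e_1,e_2)$.
So $N(e_1,e_2)$ is homogeneous, and it is infinite by Lemma~\ref{lem_complete} and homogeneity.
As it contains~$U_0$, its age is proper, and it embeds an edge with any number of isolated vertices by Proposition~\ref{prop_transversal}.
Therefore $D$ together with any number of $e_1$-leaves at~$e_2$ lies in~$\K$.

To build a given finite part of~$[D]$, we start with~$D$, all required $e_1$-leaves at~$e_2$ and sufficiently many \emph{spare} ones.
We add the remaining vertices one by one, using up two spare leaves each time.
So let $E$ be the current hypergraph and let $y$ be the next vertex.
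Choose $t\in\{e_1,e_2\}\sm\{x,f\}$ and $c\in U_0\sm\{x,f\}$.
Let $t'$ be the other vertex of the full pair, and choose $c'\in U_0-c$ with $\{c',t'\}\neq\{x,f\}$.
Then, in both applications of Lemma~\ref{lem_add}, every edge of~$E'$ other than~$U_0$ contains $e_1$ or~$e_2$.
It remains to find clean preparations.
We do this for $c,t$; the argument for $c',t'$ is the same.

Let $p$ be a spare leaf.
We shall prepare $E'-p$.
Add the $c$-leaves $w_g$, for $g\neq p$, to $E'-t$, and give each of them the second edge $t'pw_g$.
Since $p$ is isolated in $E'-t$ and no edge contains two of the~$w_g$, every irreducible subhypergraph containing $p$ or some~$w_g$ has at most three vertices.
So the result lies in~$\K$ by Proposition~\ref{prop_reducible}.
As $t$ lies in more than two edges, we can amalgamate it with~$E'$ over $E'-t$.
In the amalgam, $p$ guards all triples $tw_gt'$.
Deleting~$p$, we obtain a preparation.

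A set~$U$ as in Lemma~\ref{lem_prep} lies in $N(t,w_g)$, so it avoids~$t'$ as well as $c$ and~$t$.
But every edge of~$E'$ contains one of these three vertices.
So no such~$U$ exists, and the preparation is clean.
\end{proof}

\subsection{The remaining irreducible hypergraphs}

\begin{prop}\label{prop_irred}
Every irreducible member of~$\K$ is good.
\end{prop}

\begin{proof}
Those with at most three vertices are good by Proposition~\ref{prop_degenerate}, and there is none with four.
So by induction we may consider $D$ as above.

We first show that
\begin{txteq}\label{eq_clean}
if $ct$ is not full in~$D$, then every preparation is clean.
\end{txteq}
Let $\Sigma U$ be as in Lemma~\ref{lem_prep}; it lies in~$\K$.
Since $E'-c-t$ is a pendant extension of $D-c-t$, either $U$ is a single edge or $U\sub D-c-t$.
In the first case, $\Sigma U$ is good by Lemma~\ref{lem_sigma}.
In the second case, note that the link of~$t$ is edgeless on~$U$.
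If $U=D-c-t$, then every edge of~$D$ at~$t$ contains~$c$, and the irreducibility of~$D$ makes $ct$ full.
Hence $|\Sigma U|<|D|$, and $\Sigma U$ is good by induction.
This shows~(\ref{eq_clean}).

Now let $E\in\K$ be a finite pendant extension of~$D$ and let $y$ be a new leaf or isolated vertex.
Recall that $D$ has at least five vertices and at most one full pair.
So $D\sm\{x,f\}$ contains a pair $ct$ that is not full.
Among the at least three pairs in $D\sm\{c,t\}$, there is a pair $c't'$ that is neither full nor equal to~$xf$.
By Lemma~\ref{lem_prep} and~(\ref{eq_clean}), both applications of Lemma~\ref{lem_add} are possible, and they give $E+y\in\K$.
Thus all pendant extensions of~$D$ lie in~$\K$.
\end{proof}

\subsection{The classification}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
We saw in Section~\ref{sec_main} that the hypergraphs $H_\F$ are homogeneous.
Conversely, let $M$ be a countably infinite homogeneous triangle-free hypergraph.
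If $M$ is edgeless, then $M\cong H_\F$, where $\F$ consists of the single edge.
Otherwise, its age $\K$ is proper.
Let $\F$ contain one copy of each finite irreducible triangle-free hypergraph that does not lie in~$\K$.
Clearly, $\K\sub\Forb(\F)$.
If $F\in\Forb(\F)$, then all irreducible subhypergraphs of~$F$ lie in~$\K$.
They are good by Proposition~\ref{prop_irred}, so $F\in\K$ by Proposition~\ref{prop_reducible}.
Hence $\K=\Forb(\F)$ and $M\cong H_\F$.
\end{proof}

\end{document}
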